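\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\osc}{\operatorname{osc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The blow-up rate of Whitney spheres]{The blow-up rate of Whitney spheres under Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The curvature of a Whitney sphere moving by mean curvature is shown to blow up at the rate $\sqrt{\log|\log(T-t)|/(T-t)}$. No compact Lagrangian submanifold of $\C^m$ with zero Maslov class becomes singular more slowly, not even by a constant factor. We also prove, with no curvature assumption, that every type-II blow-up of an equivariant Lagrangian sphere is a Lawlor neck or the product of a grim reaper with a flat factor.
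\end{abstract}

\maketitle

\section{Introduction}

Let $F:L^m\times[0,T)\to\C^m$ be the mean curvature flow of a compact immersed Lagrangian submanifold, on its maximal interval of existence. We denote the second fundamental form by $A$ and write throughout
$$\sigma:=T-t,\qquad \tau:=-\log(T-t).$$
The immersion has \textit{zero Maslov class} if its Lagrangian angle $\theta$ is a real-valued function. This is automatic for spheres of dimension $m>1$. A Lagrangian sphere is \textit{equivariant} if it has the form
$$F(\cos s,\,e\sin s)=z(s)\,e,\qquad s\in[0,\pi],\quad e\in\Sp^{m-1},$$
where the \textit{profile curve} $z:\R/2\pi\mathbb Z\to\C$ is smooth, regular and odd, and has no zeros in $(0,\pi)$. The flow preserves this form. The basic example is the \textit{Whitney sphere}, given by
$$z(s)=\frac{(1+i\cos s)\sin s}{1+\cos^2s}.$$
We call $z|_{[0,\pi]}=re^{i\phi}$ the \textit{lobe}, where the polar angle $\phi:[0,\pi]\to\R$ is continuous. The sphere is \textit{simple} if $(r,\phi)$ is injective on $[0,\pi]$. This holds if its only self-intersection is a transversal double point at the origin, but a simple lobe may also wind around the origin many times.

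Neves \cite{neves} proved that a flow with zero Maslov class has no type-I singularities, that is, $\sigma\max|A|^2$ is unbounded. Hamilton's rescaling procedure then yields a \textit{type-II blow-up}. By this we mean a smooth pointed limit of flows $\lambda_j\big(F(\cdot,t_j+t/\lambda_j^2)-F(\xi_j,t_j)\big)$, where $t_j\to T$, $\lambda_j=|A|(\xi_j,t_j)$ and $\lambda_j^2(T-t_j)\to\infty$, which exists for all $t\in\R$ and satisfies $|A|\le1$.

Savas-Halilaj and Smoczyk \cite{ss} showed that for equivariant spheres with $\operatorname{Ric}\ge cr^2\operatorname{g}$, $c>0$, the blow-up is $\mathcal G\times\R^{m-1}$, where
$$\mathcal G=\{\zeta\in\C:\ e^{\operatorname{Re}\zeta}=\cos\operatorname{Im}\zeta,\ |\operatorname{Im}\zeta|<\pi/2\}$$
is the grim reaper. Viana \cite{viana} treated figure eight profile curves which meet each circle about the origin at most four times, or lie in a double cone of angle $\pi/m$. He proved that these spheres shrink to a point and that their tangent flows are planes of multiplicity two. Both results apply to the Whitney sphere, and neither determines how fast the curvature grows.

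Our first theorem needs no assumption on the profile curve. We call the local minima of $r$ in $(0,\pi)$ \textit{necks}. For $t$ close to $T$ they move along finitely many smooth paths (Lemma \ref{sturm}), and a neck \textit{pinches} if its radius tends to zero. The \textit{Lawlor neck} is the special Lagrangian with profile curve $r^m\cos m\phi=1$, $|\phi|<\pi/2m$.

\begin{thma}
Let $F_0:\Sp^m\to\C^m$, $m>1$, be any equivariant Lagrangian sphere, and let $n\ge0$ be the number of pinching necks of its flow.
\begin{enumerate}[\rm(a)]
\item Up to a similarity, every type-II blow-up is either $\mathcal G\times\R^{m-1}$ or a static Lawlor neck. The second case requires $n>0$.
\item Every tangent flow at $(0,T)$ consists of $2n+2$ static Lagrangian planes, counted with multiplicity. Each pinching neck, rotated and scaled to radius one, converges in $C^1_{\rm loc}$ to the Lawlor neck as $t\to T$.
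\end{enumerate}
\end{thma}

For simple spheres the collapse can be described precisely.

\begin{thmb}
Let $F_0:\Sp^m\to\C^m$, $m>1$, be a simple equivariant Lagrangian sphere, and suppose that no neck pinches. Then there is $\phi_\infty\in\R$ such that the following holds as $t\to T$.
\begin{enumerate}[\rm(a)]
\item The sphere shrinks to the origin, and $R:=\max|F|$ satisfies
$$\frac{R^2}{4(T-t)}=\log\tau+\frac{m+4}{2}\log\log\tau+\log\frac{2}{\pi\,\Gamma(1+\frac m2)}+o(1).$$
\item The tangent flow is unique and equals $e^{i\phi_\infty}\R^m$ with multiplicity two. The polar angles at the two poles are $\phi_\infty\pm\frac{\pi+o(1)}{4\log\tau}$.
\item The curvature satisfies
$$\max|A|=(1+o(1))\sqrt{\frac{\log|\log(T-t)|}{T-t}}.$$
Rescaled by this factor about its outermost point, the lobe converges smoothly to $e^{i\phi_\infty}\mathcal G$.
\end{enumerate}
The hypotheses are satisfied in each of the following cases:
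\begin{enumerate}[\rm(i)]
\item $F_0$ has $\operatorname{Ric}\ge0$;
\item $F_0$ is simple and $r$ has no local minimum in $(0,\pi)$;
\item $F_0$ is simple and $\osc\phi\le\pi/m$;
\item $F_0$ is simple and its entropy is less than $4$.
\end{enumerate}
\end{thmb}

Case (i) contains the spheres of \cite{ss}, in particular the Whitney sphere, and (ii), (iii) contain those of \cite{viana}. Necks of simple spheres can pinch (Remark \ref{example}), and then (b) fails by Theorem A. So among simple spheres the hypothesis is also necessary.

The rate in (c) is the slowest possible one, with or without symmetry.

\begin{thmc}
Every maximal mean curvature flow of a compact immersed Lagrangian submanifold of $\C^m$, $m\ge1$, with zero Maslov class satisfies
$$\limsup_{t\to T}\frac{(T-t)\max|A|^2}{\log|\log(T-t)|}\ge1.$$
\end{thmc}

This is a quantitative form of Neves' theorem. The Whitney sphere shows that the constant is optimal in every dimension.

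The iterated logarithm was discovered by Angenent and Vel\'azquez \cite{av}, who proved the rate in (c) for cusps formed by certain symmetric locally convex plane curves. Figure eight curves are not locally convex. For those with two axes of symmetry and monotone curvature, Coiculescu and Schwartz \cite{cs} found the limiting shape and the grim reaper at the tip; see also \cite{shapes}. Our proof gives the rate for such curves too (Remark \ref{curves}).

Wood \cite{wood} showed that type-II blow-ups of almost calibrated equivariant flows with planar asymptotics are Lawlor necks. A compact Lagrangian in $\C^m$ is never almost calibrated, but our treatment of necks follows ideas from \cite{neves,wood}. Without symmetry, Lawlor necks have been obtained at singularities whose tangent flow is a transversal pair of planes of multiplicity one \cite{lss,ls,cqz}. Stolarski and Su \cite{su} constructed non-compact flows whose necks pinch at several different polynomial rates. We do not determine the rate for pinching necks or for non-simple lobes, and we do not know whether Theorem B is stable under perturbations that break the symmetry.

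\section{Equivariant Lagrangian spheres}

\subsection{Basic facts}
On the lobe, a prime denotes the derivative with respect to arc length. Since $z(s)/\sin s$ is smooth and nowhere zero, $\phi$ is smooth, and it is even about $s=0$ and $s=\pi$. Define $\psi$ by $z'=e^{i(\phi+\psi)}$ and $\psi(0)=0$. If $k$ is the curvature of $z$, then
$$r'=\cos\psi,\qquad p:=\phi'=\frac{\sin\psi}{r},\qquad k=\phi'+\psi'.$$
The Lagrangian angle is $\theta=m\phi+\psi$, and we put $h:=\theta'=k+(m-1)p$. We recall from \cite{ss} that $|A|^2=k^2+3(m-1)p^2$, that the Ricci curvature in the direction of the lobe is $(m-1)p(k-p)=-(m-1)r''/r$, and that the flow is given by $z_t=ihz'$. With the Laplacian $\Delta f=f''+(m-1)r'f'/r$ of the sphere we have the standard equations
\begin{equation}\label{heat}
(\partial_t-\Delta)\theta=0,\qquad(\partial_t-\Delta)r^2=-2m.
\end{equation}
Moreover,
\begin{equation}\label{zm}
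(z^m)'=mr^{m-1}e^{i\theta}.
\end{equation}
So $\theta$ is constant exactly when $z^m$ traces a straight line, which gives a plane or a Lawlor neck.

Where $\cos\psi\neq0$ we regard $\phi$ as a function of $(r,t)$. Then
\begin{equation}\label{graph}
r\phi_r=\tan\psi,\qquad r\phi_t=\theta_r .
\end{equation}
If $\phi$ is viewed as a radial function of $y\in\R^{m+2}$, this reads
\begin{equation}\label{lift}
\phi_t=\frac{\Delta_y\phi+m\langle y,D\phi\rangle|D\phi|^2}{1+\langle y,D\phi\rangle^2}.
\end{equation}
This parabolic equation is regular at $y=0$, so the maximum principle is available at the poles.

\begin{lemma}\label{simple}
A simple sphere remains simple. For every equivariant sphere, $\max\phi$ is strictly decreasing and $\min\phi$ is strictly increasing in time.
\end{lemma}
\begin{proof}
The map $(r,\phi)$ is an immersion of $[0,\pi]$. At a first time when it is not injective, either two previously disjoint arcs touch at a point with $r>0$, or $\phi(0)=\phi(\pi)$. The strong maximum principle excludes both, in the second case applied to \eqref{lift}. At an extremum of $\phi$ we have $\sin\psi=0$, so \eqref{lift} holds nearby. As $\phi$ is never constant, the strong maximum principle also gives the second claim.
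\end{proof}

\subsection{Tips and necks}
We use the Sturmian theorem \cite{angenent}. Let a solution of a linear parabolic equation with smooth coefficients on an interval be nonzero at the end points. Then its number of zeros is finite for positive times, does not increase, and drops whenever a multiple zero occurs. The number of sign changes never exceeds its initial value.

\begin{lemma}\label{sturm}
For $t$ close to $T$ the critical points of $r$ in $(0,\pi)$ are nondegenerate and form finitely many smooth paths. If $r_*(t)$ is the radius along such a path, then $r_*^2+2mt$ is decreasing for a local maximum and increasing for a local minimum. If $r'$ changes sign only once at $t=0$, there are no local minima.
\end{lemma}
\begin{proof}
By \eqref{heat}, $\partial_s(r^2)$ solves a linear parabolic equation on $(0,\pi)$, and it has no zeros near the ends. So the Sturmian theorem applies. At a critical point, $\frac{d}{dt}r_*^2=(r^2)''-2m$.
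\end{proof}

From now on $t$ is close to $T$. The limits $r_*(T)$ exist. We call the local maxima \textit{tips}. Tips and necks divide the lobe into \textit{sheets}, on which \eqref{graph} holds. The two sheets containing the poles are the \textit{caps}.

\section{Evolution equations}

\subsection{Gaussian integrals}
This subsection applies to any compact flow with zero Maslov class. For $\Phi=(4\pi\sigma)^{-m/2}e^{-|F|^2/4\sigma}$, Huisken's formula \cite{huisken} states that
\begin{equation}\label{mono}
\frac{d}{dt}\int f\Phi=\int\Big((\partial_t-\Delta)f-f\,\Big|H+\frac{F^\perp}{2\sigma}\Big|^2\Big)\Phi .
\end{equation}
It holds with any centre, and it bounds the volume in balls of radius $\varrho$ by $C\varrho^m$. Following Neves \cite{neves}, take $f=1$ and $f=\theta^2$, and use $(\partial_t-\Delta)\theta^2=-2|H|^2$. For the rescaled immersion $\tilde F=F/\sqrt\sigma$ this gives
\begin{equation}\label{diss}
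\int^\infty D(\tau)\,d\tau<\infty,\qquad D:=\int\big(|\tilde H|^2+|\tilde F^\perp|^2\big)e^{-|\tilde F|^2/4}.
\end{equation}
We also need White's regularity theorem \cite{white}.

\begin{proposition}\label{white}
There is $\varepsilon_0>0$ such that the following holds for smooth mean curvature flows which are properly immersed in a ball about the origin.
\begin{enumerate}[\rm(a)]
\item If the Gaussian density $\lim_{t\to T}\int\Phi$ is less than $1+\varepsilon_0$, then $A$ and its derivatives are bounded near $(0,T)$.
\item If a sequence of such flows converges as measures to a static plane of multiplicity one, then it converges smoothly on compact sets.
\end{enumerate}
\end{proposition}

\subsection{The flow near the origin}
We return to equivariant spheres and set
$$\mu:=\frac m2,\quad x:=\frac{r^2}{4\sigma},\quad G(x):=x^\mu e^{-x},\quad v:=\sin\psi,\quad E:=Gv.$$
The quantity $E$ is the familiar first integral of self-shrinking profile curves \cite{al,anciaux}. For a general solution it obeys a maximum principle.

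\begin{lemma}
On each sheet, in the variables $(x,\tau)$, we have
\begin{gather}
\tan\psi=2x\phi_x,\qquad 2G\phi_\tau=G\psi_x+G_x\tan\psi,\label{phi}\\
E_\tau=xE_{xx}\cos^2\psi+(x-\mu)E_x+\frac{xv}{G}E_x^2.\label{E}
\end{gather}
Wherever $V:=\log|v/x|$ is finite, including at a pole,
\begin{equation}\label{V}
V_\tau=xV_{xx}\cos^2\psi+xV_x^2+(\mu+2-x)V_x+(\mu+1)\frac{v^2}{x}-1.
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{graph} gives $\phi_\tau=\frac12\psi_x+(\mu-x)\phi_x$, which is \eqref{phi}. Where $E\ne0$ put $U=\log|E|$. Then $U_x=\psi_x\cot\psi+(\mu-x)/x$, so $2\phi_\tau=U_x\tan\psi$ and $(\tan\psi)_\tau=x(U_x\tan\psi)_x$. Dividing by $\tan\psi/\cos^2\psi$ we get
$$U_\tau=xU_{xx}\cos^2\psi+xU_x^2+(x-\mu)U_x .$$
This implies \eqref{E}, and $U=V+(\mu+1)\log x-x$ gives \eqref{V}. At a pole $\phi$ and $v/x$ are smooth in $x$, since they are smooth and even in $r$.
\end{proof}

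\begin{lemma}\label{origin}
Let $K>0$. As $t\to T$ the following holds.
\begin{enumerate}[\rm(a)]
\item $x\to0$ at pinching necks, $x\to\infty$ at all other critical points of $r$, and $\max|E|\to0$.
\item In every tangent flow at $(0,T)$, each cap and each sheet adjacent to a pinching neck contributes one static plane. The other sheets contribute nothing.
\item On each cap, $\phi_x\to0$ in $C^\infty([0,K])$ and $\sigma|A|^2\to0$ on $\{x\le K\}$.
\item On the union of the two sheets adjacent to a pinching neck, the oscillation of $\theta$ over $\{x\le K\}$ tends to zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $x_*=r_*^2/4\sigma$. By Lemma \ref{sturm}, $e^{-\tau}(x_*-\mu)$ decreases at a tip and increases at a neck, with limit $r_*(T)^2/4$. If $r_*(T)>0$, then $x_*\to\infty$. Otherwise $x_*\ge\mu$ at a tip and $x_*\le\mu$ at a neck.

Given $\tau_j\to\infty$, use \eqref{diss} to find $\hat\tau_j\ge\tau_j$ with $\hat\tau_j-\tau_j\to0$ and $D(\hat\tau_j)\to0$. At these times, on the rescaled lobe, $v$ and $v'=(h-mp)\cos\psi$ tend to zero in $L^2$ over every annulus about the origin. Hence $v\to0$ uniformly over every annulus. Since $|v|=1$ at critical points, $x_*(\hat\tau_j)$ tends to $\infty$ at tips and to $0$ at pinching necks. The monotonicity of $e^{-\tau}(x_*-\mu)$ gives the same for $x_*(\tau_j)$.

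Since $G$ vanishes at $0$ and at $\infty$, we have $\max|E|\to0$ at the times $\hat\tau_j$, and $E\to0$ at the ends of all sheets as $\tau\to\infty$. The maximum principle for \eqref{E} completes the proof of (a).

(b), (c) Consider the flows $\lambda_jF(\cdot,T+t/\lambda_j^2)$, $t<0$, where $\lambda_j\to\infty$. By (a), the sheets named in (b) are graphs over intervals exhausting $0<r<\infty$, with $\phi_r\to0$ locally uniformly, and the other sheets leave every compact set. The angle $\phi$ is bounded by Lemma \ref{simple}. By interior estimates for \eqref{lift}, a subsequence of each graph converges smoothly for $r>0$ to a solution with $\phi_r=0$, hence to a constant. The volume bound shows that no mass concentrates at the origin. This proves (b), and (c) follows from Proposition \ref{white}(b).

(d) Let $\phi^\pm$ be the two rescaled sheets, and pass to a subsequence as above. By \eqref{graph} the signed area $\int_{r_*}^1(\phi^+-\phi^-)\,r\,dr$ has time derivative $(\theta^+-\theta^-)|_{r=1}$. The area converges to a quantity independent of time. So $\theta$ converges on both sheets to the same constant $\bar\theta$. As $\theta$ is bounded, it converges locally in $L^2$ across the origin.

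Let $\eta$ be a cut-off function on $\C^m$ which equals one on a large ball. On the two sheets, $f=\eta^2(\theta-\bar\theta)^2$ satisfies $(\partial_t-\Delta)f\le C(\theta-\bar\theta)^2$ on the support of $D\eta$, and $(\partial_t-\Delta)f\le0$ elsewhere. Apply \eqref{mono} on $[-2,-1)$, with centre at any point of these sheets with $t=-1$ and $x\le K$. It bounds $f$ at that point by integrals which tend to zero uniformly.
\end{proof}

\subsection{Angles and areas}\label{areas}
Throughout this subsection we assume:
\begin{equation}\tag{$*$}\label{star}
\text{the lobe is simple, it has no necks, and }R(t)\to0.
\end{equation}
All statements are for large $\tau$. A dot denotes $d/d\tau$, and $c,C$ are positive constants independent of $\tau$.

Put $X:=R^2/4\sigma$, so that $X\to\infty$ and $Xe^{-\tau}\to0$. The lobe consists of an outgoing cap $\phi_-$ and a returning cap $\phi_+$, both defined for $x\in[0,X]$. After a complex conjugation we may assume $\psi=\pi/2$ at the tip. Put $\psi_-=\psi$ on the first cap and $\psi_+=\pi-\psi$ on the second, and define
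$$w:=\phi_+-\phi_-,\qquad \alpha:=w|_{x=0},\qquad q:=-2xw_x=\tan\psi_++\tan\psi_-.$$
Near the tip $w>0$. Since the lobe is simple, $w>0$ on $[0,X)$.

As in \cite{ss}, the enclosed area $\int_0^Rw\,r\,dr=2\sigma\int_0^Xw\,dx$ has $t$-derivative $\theta(0)-\theta(\pi)=-\pi-m\alpha$. It vanishes at time $T$. Therefore
\begin{equation}\label{area}
\begin{gathered}
\int_0^Xq\,dx=2\int_0^Xw\,dx=\pi+m\int_0^\infty e^{-u}\alpha(\tau+u)\,du,\\
\int_0^X\frac qx\,dx=2\alpha .
\end{gathered}
\end{equation}
We will work with averages of the opening angle $\alpha$. For fixed $K\ge1$ let
$$\Gamma_K:=\int_0^KG\,dx,\quad I_K:=\frac1{\Gamma_K}\int_0^KwG\,dx,\quad I:=I_1,\quad Y:=\frac{\pi}{2I}.$$

\begin{lemma}\label{rough}
On both caps,
\begin{equation}\label{slope}
v\ge-Cxe^{-\tau}\qquad\text{and}\qquad|v|\le Cx/X.
\end{equation}
Moreover $I\to0$, $e^{\varepsilon\tau}I\to\infty$ for every $\varepsilon>0$, and $I^{-1}\le X\le CI^{-2}$.
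\end{lemma}
\begin{proof}
By Lemma \ref{origin} we can choose $\tau_0$ such that $|v|/x<1/(\mu+3)$ at time $\tau_0$ and $X>2\mu+4$ from then on. Let $B$ be either $\mu+2+\delta e^\tau$ or $\mu+2+\delta X$, with $0<\delta\le1/2$ so small that $B(\tau_0)\le\mu+3$. Since $\dot X\le X$, both choices satisfy $\dot B\le B-\mu-2$.

We claim that $-v/x<1/B$ for the first choice and $|v|/x<1/B$ for the second. This holds at time $\tau_0$ and at the tip. At a first point of equality,
$$V_\tau\ge-\dot B/B\ge(\mu+2)/B-1.$$
But \eqref{V} and $v^2/x\le1/B$ give $V_\tau\le(\mu+1)/B-1$. This remains true if the point is $x=0$, where $V_x\le0$. The contradiction proves \eqref{slope}. In particular,
\begin{equation}\label{almost}
\tan\psi_\pm\ge-Cxe^{-\tau},\qquad w_x\le Ce^{-\tau}.
\end{equation}

By \eqref{area} the integral of $w>0$ is bounded, and $w-\alpha\to0$ on every interval $[0,K]$. Hence $\alpha\to0$ and $I\to0$.

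By \eqref{phi}, $w_\tau=(\beta xw_x)_x+(\mu-x)w_x$, where
$$\beta=\int_0^1\frac{du}{1+4x^2(\partial_x\phi_-+uw_x)^2}\longrightarrow1\quad\text{in }C^1([0,K]).$$
Given $\varepsilon>0$, fix $K$ so large that $f=(K-x)^2$ satisfies
$$xf_{xx}+(\mu+1-x)f_x=2x+2(x-\mu-1)(K-x)>-\varepsilon f\quad\text{on }[0,K].$$
For large $\tau$, $e^{-\varepsilon\tau}f$ is then a strict subsolution of the equation for $w$. It vanishes at $x=K$, and at $x=0$ the equation reads $w_\tau=(\mu+1)w_x$. The maximum principle gives $w\ge c\,e^{-\varepsilon\tau}f$. Since $\varepsilon$ was arbitrary, $e^{\varepsilon\tau}I\to\infty$.

By \eqref{slope}, $|w_x|\le C/X$ on $[0,cX]$. As $w$ takes the value $I$ in $[0,1]$, we get $w\ge I/2$ on an interval of length $cIX$. So $I^2X\le C$, and consequently $X^2e^{-\tau}\to0$. Finally, \eqref{area} and \eqref{almost} give
$$\frac\pi2\le\int_0^1w\,dx+XI+CX^2e^{-\tau}=XI+o(1),$$
whence $X\ge1/I$.
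\end{proof}

The next lemma controls $E$ by the recent positions of the tip. Let $M(\tau):=\max|E|$.

\begin{lemma}\label{barrier}
There are constants $\tau_0,c_0,C>0$ with the following properties.
\begin{enumerate}[\rm(a)]
\item If $0\le\Lambda\le\tau-\tau_0$, then $M(\tau)\le\max_{[\tau-\Lambda,\tau]}G(X)+Ce^{-c_0\Lambda}$.
\item If $Z\le\sqrt\tau$ is a number with $X\le Z$ on $[\tau-2\log Z,\tau]$, then $E\ge(1-C/x)\,G(Z)$ at time $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both parts $u$ denotes the time elapsed since the start of the interval.

(a) Regard $a=\cos^2\psi$ as a given coefficient. Where $|E|>0$, it solves $f_\tau=\mathcal Qf$ with
$$\mathcal Qf:=axf_{xx}+(x-\mu)f_x+(1-a)\,xf_x^2/f.$$
For large $\tau$ we have $a\ge1/2$ on $[0,2\mu]$. Hence there is $c_0>0$ with
$$\frac{\mathcal Q\sqrt G}{\sqrt G}=-\frac{a\mu}{2x}-\frac{(x-\mu)^2}{4x}<-c_0.$$
Adding a positive constant to $f$ does not increase $\mathcal Qf$. So the function $\max G(X)+Ce^{-c_0u}\sqrt{G(x)}$ is a strict supersolution. For $C=\max\sqrt G$ it exceeds $|E|$ initially, at $x=0$ and at $x=X$, and therefore everywhere.

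(b) By \eqref{slope} and $G(Z)\ge e^{-\sqrt\tau}$, we have $E>-G(Z)$ on the whole time interval. Put
$$x_0=2\mu+8,\qquad f=\frac{2x_0+2Ze^{-u/2}}{x}.$$
We claim that $E>(1-f)G(Z)$. This holds wherever $f\ge2$, in particular initially and for $x\le x_0$. It holds at the tip because $G(X)\ge G(Z)$. At a first point of equality we thus have $x_0<x<X$ and $f<2$, and
$$E_\tau\le-f_\tau\, G(Z)\le\tfrac12f\,G(Z).$$
On the other hand \eqref{E}, $v\ge-1$ and $G(x)\ge G(Z)$ give
$$\frac{E_\tau}{G(Z)}\ge-\frac{2f}{x}+\frac{(x-\mu)f}{x}-\frac{f^2}{x}\ge f\Big(1-\frac{\mu+4}{x}\Big)>\frac f2 .$$
This proves the claim. At the final time, $f=(2x_0+2)/x$.
\end{proof}

Write \eqref{phi} as $\mp2G\partial_\tau\phi_\pm=(G\psi_\pm)_x+G_x(\tan\psi_\pm-\psi_\pm)$. On $[0,K]$ the last term is bounded by $CG|v|^3/x\le CM/X^2$, by \eqref{slope}. Hence for fixed $K$,
\begin{equation}\label{flux}
\frac{d}{d\tau}\int_0^K\phi_\pm G\,dx=\mp\frac12E_\pm(K,\tau)+o(M),
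\end{equation}
where $E_\pm$ denotes $E$ on the respective cap. In particular $|\dot I|\le CM$.

\begin{lemma}\label{slow}
The function $Y^6$ is Lipschitz in $\tau$. Moreover, for fixed $K$,
$$Y-o(1)\le X\le C\tau^{1/3},\quad M\le CG(Y),\quad\int_0^K|\partial_x\phi_\pm|\,dx=O(Y^{-3}).$$
\end{lemma}
\begin{proof}
Let $\varepsilon=c_0/(2m+12)$. Call $\tau$ a \textit{record} if the function $e^{\varepsilon\tau}I$ attains its maximum over $[\tau_0,\tau]$ at $\tau$. By Lemma \ref{rough} there are arbitrarily large records. At such a time put $\Lambda=\frac1{2\varepsilon}\log(1/I(\tau))$, which is $o(\tau)$. On $[\tau-\Lambda,\tau]$ we have $I\le e^{\varepsilon\Lambda}I(\tau)=I(\tau)^{1/2}$, and so $X\ge I(\tau)^{-1/2}$. Lemma \ref{barrier}(a) yields
\begin{equation}\label{poly}
|\dot I|\le CM\le CG(I^{-1/2})+CI^{m+6}\le CI^{m+6}.
\end{equation}
Thus $e^{\varepsilon\tau}I$ has positive derivative at every large record. Since the records form a closed set, every large time is a record, and \eqref{poly} holds for all large $\tau$.

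It follows that $Y^6$ is Lipschitz and that $X\le CY^2\le C\tau^{1/3}$. On $[0,K]$ we have $|\partial_x\phi_\pm|\le C\min\{I,Mx^{-\mu-1}\}$. Splitting the integral at $x=I^2$ bounds it by $C(I^3+MI^{-m})\le CI^3$. In particular,
\begin{equation}\label{alpha}
\alpha=I+O(Y^{-3}),\qquad I_K=I+O(Y^{-3}).
\end{equation}
By \eqref{area} and \eqref{almost}, $\pi/2\le X\alpha+CX^2e^{-\tau}$, so $X\ge Y-o(1)$. The Lipschitz bound also implies that
\begin{equation}\label{window}
Y\text{ varies by }o(1)\text{ on }[\tau-Y(\tau)^2,\tau+Y(\tau)^2].
\end{equation}
Now Lemma \ref{barrier}(a) with $\Lambda=Y^2$ gives $M\le CG(Y)$.
\end{proof}

The right hand side of \eqref{flux} will turn out to be of size $G(X)$, so we need to know $X$ up to an additive error $o(1)$. We obtain this by comparing the mass and the barycentre of the measure $q\,dx$ with those of a grim reaper.

\begin{lemma}\label{bary}
$X=Y+\mu+\log2+o(1)$.
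\end{lemma}
\begin{proof}
By \eqref{alpha} and \eqref{window}, the time integral in \eqref{area} equals $(1+o(1))I$. Hence
\begin{equation}\label{moments}
\int_0^Xq\,dx\to\pi,\qquad\int_0^X\frac Yx\,(x-Y)\,q\,dx=Y\Big(\int_0^Xq\,dx-2Y\alpha\Big)\to\pi\mu .
\end{equation}
By \eqref{almost} and Lemma \ref{slow}, the negative part of $q$ and the interval $[0,1]$ contribute $o(1)$ to both integrals. For $1\le x\le Y$ we have
\begin{equation}\label{tail}
|v|\le CG(Y)/G(x)\le Ce^{-(Y-x)/2}\qquad\text{and}\qquad Y/x\le1+Y-x.
\end{equation}
So the contribution of $[1,Y-K]$ to both integrals is small for large $K$, uniformly in $\tau$.

Let $Q(s):=2(e^{2s}-1)^{-1/2}$ for $s>0$ and $Q(s):=0$ for $s\le0$. This is $2\tan\psi$ if $\sin\psi=e^{-s}$, and that substitution shows
$$\int Q\,ds=\pi,\qquad\int sQ\,ds=-2\int_0^{\pi/2}\log\sin\psi\,d\psi=\pi\log2 .$$

Put $S=X-Y$ and $S^*=\limsup S\in[0,\infty]$. Choose $\tau_j\to\infty$ such that $S(\tau_j)\to S^*$ and $S\le S(\tau_j)+o(1)$ on $[\tau_j/2,\tau_j]$. By \eqref{window}, Lemma \ref{barrier}(b) applies at $\tau_j$ with $Z=X(\tau_j)+o(1)$. It gives
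$$\liminf_{j\to\infty}q(X-s,\tau_j)\ge Q(s)\qquad\text{for all }s>0 .$$
Since the total masses agree in the limit, $q(X-s,\tau_j)\to Q(s)$ in $L^1$.

If $S^*$ were infinite, the interval $[X-1,X]$ would make an unbounded positive contribution to the second integral in \eqref{moments}, while the remaining contribution is bounded below. So $S$ is bounded. By \eqref{moments} and \eqref{tail}, every sequence of times tending to infinity now has a subsequence along which the measures $q(Y+s)\,ds$ converge weakly to a positive measure with mass $\pi$ and barycentre $\mu$. Along $\tau_j$ the limit is $\nu^*=Q(S^*-s)\,ds$. Its barycentre is $S^*-\log2$, so $S^*=\mu+\log2$.

Suppose that $S\to S_0<S^*$ along another sequence, with limit measure $\nu$. Then $\nu$ vanishes on $(S_0,\infty)$. Lemma \ref{barrier}(b) with $Z=Y+S^*+o(1)$ shows that $\nu\ge\nu^*$ on $(-\infty,S_0]$. Hence $\int(s-S_0)\,d(\nu-\nu^*)<0$. This is impossible, because $\nu$ and $\nu^*$ have the same mass and the same barycentre.
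\end{proof}

\begin{proposition}\label{asym}
Under the assumption \eqref{star}, statements {\rm(a)} and {\rm(b)} of Theorem {\rm B} hold. Furthermore $2X\osc\phi\to\pi$, and
\begin{equation}\label{profile}
\phi\to\phi_\infty,\qquad\sin\psi-e^{x-X}\to0
\end{equation}
uniformly on the lobe.
\end{proposition}
\begin{proof}
By Lemma \ref{bary}, $X$ shares the property \eqref{window}. So Lemma \ref{barrier} gives
\begin{equation}\label{sharp}
\big(1-C/x-o(1)\big)G(X)\le E\le(1+o(1))\,G(X).
\end{equation}
With \eqref{slope} and \eqref{tail}, this proves the statement about $\sin\psi$. By \eqref{almost}, $\osc\phi=\alpha+O(Xe^{-\tau})$, so $2X\osc\phi\to\pi$.

Let $\epsilon_K$ stand for any quantity with $\limsup_{\tau\to\infty}|\epsilon_K|\le C/K$, where $C$ is independent of $K$. By \eqref{flux} and \eqref{sharp}, the averages $\bar\phi_\pm=\Gamma_K^{-1}\int_0^K\phi_\pm G\,dx$ satisfy
\begin{equation}\label{ode}
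\frac{d\bar\phi_\pm}{d\tau}=\mp(1+\epsilon_K)\frac{G(X)}{2\Gamma_K}.
\end{equation}
Put $X_K:=\pi/(2I_K)+\mu+\log2$. By \eqref{alpha} and Lemma \ref{bary}, $X_K=X+o(1)$. Since $I_K=\bar\phi_+-\bar\phi_-$, we obtain
$$\dot X_K=(1+\epsilon_K)\frac{2}{\pi\Gamma_K}X_K^{\mu+2}e^{-X_K},\qquad
\frac{d}{d\tau}\frac{e^{X_K}}{X_K^{\mu+2}}=(1+\epsilon_K)\frac{2}{\pi\Gamma_K}.$$
Integrating and then letting $K\to\infty$ yields
$$\lim_{\tau\to\infty}\frac{e^X}{\tau X^{\mu+2}}=\frac{2}{\pi\Gamma(\mu+1)}.$$
Taking logarithms gives first $X=(1+o(1))\log\tau$ and then (a).

For large $K$, \eqref{ode} shows that $\bar\phi_\pm$ are eventually monotone. As $\osc\phi\to0$, the angle $\phi$ converges uniformly to a constant $\phi_\infty$. Integrating \eqref{ode} over $[\tau,\infty)$ gives $\bar\phi_\pm-\phi_\infty=\pm(\frac12+\epsilon_K)I_K$. By Lemma \ref{slow}, $\bar\phi_\pm=\phi_\pm(0)+O(Y^{-3})$. Letting $K\to\infty$ and using Lemma \ref{origin}(b), we get (b).
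\end{proof}

\section{Rescaling the singularity}

We use the standard derivative estimates: if $|A|\le\lambda$ on a time interval $[t-\lambda^{-2},t]$, then $|\nabla^lA|\le C_l\lambda^{l+1}$ at time $t$.

\medskip
{\bf Proof of Theorem A.}
The first statement in (b) is Lemma \ref{origin}(b). For the second, divide $z$ by its value at the neck. By Lemma \ref{origin}(a),(d), the resulting curves solve \eqref{zm} with initial value $1$, on intervals exhausting $\R$, and $e^{i\theta}$ tends uniformly to $i$ or to $-i$. So they converge in $C^1_{\rm loc}$ to the branch of $\operatorname{Re}z^m=1$ through $1$.

For (a), consider a type-II blow-up with base points $(\xi_j,t_j)$. After passing to a subsequence there are two cases.

{\bf Case 1.} $\lambda_jr(\xi_j,t_j)$ is bounded. Since $\lambda_j^2(T-t_j)\to\infty$, every compact part of the limit flow comes from the region $\{x\le1\}$. So it comes from a cap or from the two sheets at a pinching neck. Lemma \ref{origin}(c) excludes a cap. Hence $n>0$, and by Lemma \ref{origin}(d) the limit has constant Lagrangian angle. It is complete, equivariant and not flat, so it is a static Lawlor neck by \eqref{zm}.

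{\bf Case 2.} $\lambda_jr(\xi_j,t_j)\to\infty$. Since $|p|\le1/r$, the limit is the product of $\R^{m-1}$ with an eternal curve shortening flow, and $h/\lambda_j$ converges to its curvature $k_\infty$. To see that this curve is convex we adapt an argument of Altschuler \cite{altschuler}. The function $W(t)=\int_0^\pi|\partial_s\theta|\,ds$ is locally Lipschitz, and for almost every $t$,
$$\frac{dW}{dt}=\int_0^\pi\operatorname{sign}(\partial_s\theta)\,\partial_s\Delta\theta\,ds.$$
At the ends of a maximal interval $(s_1,s_2)$ on which $h\ne0$ we have $\theta'=0$. There $\Delta\theta$ equals $\theta''$, or $m\theta''$ at a pole. So this interval contributes $-|\Delta\theta(s_1)|-|\Delta\theta(s_2)|$, and
$$\int_0^T\sup\big\{|h'(s,t)|:\ h(s,t)=0\big\}\,dt\le W(0).$$
This integral is scale invariant. A simple zero of $k_\infty$ would therefore contribute a fixed amount to it at times arbitrarily close to $T$, so there is none. By the Sturmian theorem $k_\infty$ never changes sign, and by the strong maximum principle it never vanishes. An eternal, locally strictly convex solution whose curvature attains its maximum in space and time is a translating soliton \cite{hamilton}, hence a grim reaper. \hfill$\square$

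\medskip
The next lemma reduces Theorem B to the situation of Section \ref{areas}. Its proof uses Huisken's distance comparison \cite{distance}.

\begin{lemma}\label{collapse}
If the sphere is simple and no neck pinches, then \eqref{star} holds for $t$ close to $T$.
\end{lemma}
\begin{proof}
If the radius of some tip tends to zero, any adjacent neck would pinch. Then there are no necks and \eqref{star} holds. Suppose instead that all critical points stay in $\{r>4r_0\}$ for some $r_0>0$. Each cap is then a proper flow in the ball of radius $4r_0$, with Gaussian density one at $(0,T)$. By Proposition \ref{white}, after decreasing $r_0$, both caps extend smoothly to $t=T$ as graphs over $r\le4r_0$. By the strong maximum principle for \eqref{lift}, their polar angles differ by at least some $c>0$ on $r\le3r_0$ up to time $T$.

The part of the lobe with $r\ge r_0$ is an arc of bounded length. Lift it to the universal cover of $\C\setminus\{0\}$, where it is embedded. For two points on it, let $d$ be their distance in the flat metric and $l$ the length of the arc between them. By the preceding paragraph, $d/l$ has a positive lower bound if one of the points has $r\le2r_0$. So if the minimum $\lambda$ of $d/l$ is small, it is attained at points $z_1,z_2$ with $r>2r_0$ and $d=|z_2-z_1|<r_0$.

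Put $e=(z_2-z_1)/d$. The first variation of $d-\lambda l$ gives $\langle e,z_1'\rangle=\langle e,z_2'\rangle$. Hence one of $z_2'\pm z_1'$ is a multiple of $e$. The second variation in the corresponding direction gives $\langle e,z_2''-z_1''\rangle\ge0$.

Up to a tangential motion the lobe moves with velocity $z''-(m-1)z/|z|^2$. The derivative of the last vector field is bounded by $C=(m-1)/r_0^2$ on $\{r\ge r_0\}$. Thus $d_t\ge-Cd$ and $l_t\le Cl$ at the minimizing pair. It follows that $d/l$ has a positive lower bound up to time $T$. But by Theorem A a grim reaper arises as a blow-up of this arc, and on it $\inf d/l=0$. This is a contradiction.
\end{proof}

{\bf Proof of Theorem B.}
Parts (a) and (b) follow from Lemma \ref{collapse} and Proposition \ref{asym}. For (c), let
$$\kappa:=\frac{R}{2\sigma}=\sqrt{X/\sigma},\qquad\kappa_0:=\sqrt{\log\tau/\sigma}.$$
Then $\kappa/\kappa_0\to1$, $\kappa_0$ is increasing, and $|\nabla x|\le\kappa$.

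Suppose that $\max|A|/\kappa_0$ is unbounded. Choose points $(\xi_j,t_j)$ at which it reaches new maxima tending to infinity, and rescale by $\lambda_j=|A|(\xi_j,t_j)$. By the derivative estimates, the time slices subconverge smoothly to a limit which is not flat. On rescaled intrinsic balls of fixed radius, $x$ varies by $o(1)$. By \eqref{profile}, so do $\phi$ and $\psi$. The tangent plane at $z(s)e$ is
$$e^{i\phi}\big(\R\,e^{i\psi}e\oplus e^\perp\big),\qquad e^\perp\subset\R^m.$$
If $X-x\to\infty$, then $\sin\psi\to0$. If $X-x$ stays bounded, then $\lambda_jr\to\infty$ and $e$ varies by $o(1)$. Either way the limit has a constant tangent plane, a contradiction. Hence $|A|\le C\kappa$.

Consequently the time slices, rescaled by $\kappa$ about arbitrary points, subconverge smoothly. If $X-x\to\infty$ at these points, the limit is flat, as above. Otherwise we may centre at the tip. After a rotation by $-\phi_\infty$, \eqref{profile} shows that the limit curve $\zeta$ satisfies
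$$\zeta(0)=0,\qquad\zeta'=e^{i\psi},\qquad\sin\psi=e^{\operatorname{Re}\zeta}.$$
Wherever it is not vertical, its curvature equals $e^{\operatorname{Re}\zeta}$. Being smooth, it is either $\mathcal G$ or a vertical line. The line is excluded because $\kappa R\osc\phi=2X\osc\phi\to\pi$. The maximal curvature of $\mathcal G$ is one, so $\max|A|/\kappa\to1$. This proves (c).

It remains to check (i)--(iv). Case (ii) follows from Lemma \ref{sturm}. In case (i), $r''\le0$, so $r'=\cos\psi$ decreases from $1$ to $-1$. Thus $r'$ changes sign once, and $\sin\psi$ does not change sign, so $\phi$ is monotone. If two parameters had the same $(r,\phi)$, then $\phi$ would be constant and $|r'|=1$ between them, which is absurd. So the sphere is simple and Lemma \ref{sturm} applies again. In case (iii), Lemma \ref{simple} gives $\osc\phi\le\pi/m-c$ near $T$, whereas the polar angle of the Lawlor neck has oscillation $\pi/m$. So $n=0$ by Theorem A(b). In case (iv) the Gaussian density $2n+2$ at $(0,T)$ is less than $4$ by \eqref{mono}. \hfill$\square$

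\begin{remark}\label{example}
Necks of simple spheres can pinch for every $m>1$; compare \cite{neves,viana} for $m=2$. Take a lobe with $\inf p/r>0$, a condition which is preserved \cite[Section 3]{ss}. Cut it by two rays $\phi=\phi_1$ and $\phi=\phi_2$, with $m(\phi_2-\phi_1)>\pi$, into three regions. The area of each decreases at a rate equal to the increment of $\theta$ along its arc. These rates are at most $m\osc\phi+\pi$, and for the middle region the rate is at least $m(\phi_2-\phi_1)-\pi$. If the middle area is small enough compared with the other two, the flow becomes singular while those are still positive. The sphere does not shrink to a point, so a neck pinches by Theorem B.
\end{remark}

\begin{remark}\label{curves}
In case (ii) of Theorem B, the assumption $m>1$ served only to keep the open lobe away from the origin. For $m=1$ this follows from the proof of Lemma \ref{sturm}, since $|z|^2$ cannot acquire a local minimum in $(0,\pi)$. So (a)--(c) hold with $m=1$ for the curve shortening flow of every point symmetric figure eight satisfying (ii), for example the lemniscate of Bernoulli.
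\end{remark}

We now drop the symmetry. The idea behind Theorem C is that, at suitable times, \eqref{diss} forces the flow to consist of almost flat discs in a ball of radius nearly $2\sqrt{\sigma\log\tau}$. A singularity can form at the centre only if two of these discs become connected near it. This requires a mountain pass of $|F|$ to travel inwards, and such a point cannot move much faster than $\max|A|$. The following lemma supplies the topological step.

\begin{lemma}\label{merge}
Let $L$ be a compact manifold, $u$ a smooth function on $L\times[t_1,T)$ and $\mathcal U=\{u\le0\}$. Suppose that at each point with $u=0$ and $\nabla u=0$, either $u_t>0$ or $\nabla^2u$ has at least two negative eigenvalues. Then every locally constant function on $\mathcal U\cap\{t=t_1\}$ extends to a locally constant function on $\mathcal U$.
\end{lemma}
\begin{proof}
We first show that each point $(\xi,t_2)\in\mathcal U$ with $t_2>t_1$ has arbitrarily small neighbourhoods $N$ for which $N^-:=N\cap\mathcal U\cap\{t<t_2\}$ is nonempty and connected. This is clear if $u<0$. If $u=0$ and $\nabla u\ne0$, use $u$ and $t$ as two of the coordinates. If $u=0$ and $u_t>0$, then $\mathcal U$ is locally the region below a graph over $L$, and a suitable product neighbourhood works.

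In the remaining case choose coordinates $(\xi',\xi'')$ such that $u$ is strictly concave in $\xi'\in\R^2$. Let $N=B\times N''$, where $B$ is a small closed disc and $N''$ is a ball in the variables $(\xi'',t)$, so small that $u<0$ on $\partial B\times N''$. By concavity, each point of $N^-$ is joined within $N^-$ by a segment to the connected set $\partial B\times(N''\cap\{t<t_2\})$.

Now consider extensions to the compact sets $\mathcal U\cap\{t\le t_2\}$. They are unique: the set where two of them differ is compact and relatively open, and since $N^-\neq\emptyset$ it has no earliest point. If an extension exists up to $t_2$, it exists slightly longer, because its finitely many level sets have disjoint neighbourhoods. If it exists for all times less than $t_2$, give $(\xi,t_2)$ the constant value taken on $N^-$. This defines a locally constant extension up to $t_2$. So the extension exists up to every $t_2<T$.
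\end{proof}

{\bf Proof of Theorem C.}
Suppose that for some $0<\beta_0<1$ and all $t$ close to $T$,
$$\max|A|\le a(t):=\sqrt{\beta_0\log\tau/\sigma}.$$
We show that $|A|$ stays bounded near any given point of $\C^m$, which we take to be the origin. As the flow remains in a compact set, this contradicts the maximality of $T$.

Fix $\beta_1\in(\beta_0,1)$. By \eqref{diss} there are times $t_1$ arbitrarily close to $T$ with $D(\tau_1)\le1/\tau_1$. Here $\sigma_1,\tau_1$ correspond to $t_1$, and $o(1)$ refers to $t_1\to T$ along such times. Put $\rho=2\sqrt{\beta_1\log\tau_1}$.

{\bf Claim.} At time $t_1$ the set $\{|F|\le\rho\sqrt{\sigma_1}\}\subset L$ has finitely many components, and $\int\Phi\le1+o(1)$ over each of them.

To prove this we work with $\tilde F(\cdot,t_1)$ and omit the tilde. The derivative estimates bound each $|\nabla^lA|$ by a power of $\log\tau_1$. Moreover, for some $\gamma>0$,
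$$\int_{\{|F|\le\rho+2\}}|F^\perp|^2\le e^{(\rho+2)^2/4}\,\tau_1^{-1}\le\tau_1^{-\gamma}.$$
Let $\delta=\gamma/(2m+12)$ and $d=\tau_1^{-2\delta}$. Intrinsic balls of radius $d$, scaled to unit size, are smoothly close to flat discs. On them we have the interpolation inequality
$$|F^\perp|+d^2|\nabla^2F^\perp|\le C\big(d^{-m/2}\|F^\perp\|_{L^2}+d^3\sup|\nabla^3F^\perp|\big),$$
where $\nabla$ is the normal connection. Hence
\begin{equation}\label{small}
|F^\perp|+|\nabla^2F^\perp|\le\tau_1^{-2\delta}(\log\tau_1)^C\qquad\text{on }\Omega:=\{|F|\le\rho+1\}.
\end{equation}
Differentiating $F=F^\top+F^\perp$ in an orthonormal frame gives $\nabla_jF^\perp=-A(e_j,F^\top)$ and $\nabla_jF^\top=e_j+\sum_l\langle A_{jl},F^\perp\rangle e_l$. With the Codazzi equation we obtain
$$|\nabla_{F^\top}A+A|\le|\nabla^2F^\perp|+C|A|^2|F^\perp|.$$
The flow of $-F^\top$ preserves $\Omega$. So $\langle\nabla_{F^\top}A,A\rangle\ge0$ at a point where $|A|$ attains its maximum over $\Omega$. There $|A|\le|\nabla_{F^\top}A+A|$, and \eqref{small} yields $|A|\le\tau_1^{-\delta}$ on $\Omega$.

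By \eqref{small}, $\rho$ is a regular value of $|F|$, so there are finitely many components. On each of them choose a point minimizing $|F|$. At this point $|F|=|F^\perp|=o(1)$. Since $\rho^2\tau_1^{-\delta}\to0$, a neighbourhood of the point is a graph with height and gradient $o(1)$ over the disc of radius $\rho+\frac12$ in its tangent plane. On the boundary of this graph $|F|>\rho$, so it contains the whole component. This proves the claim.

We return to the original scale and define
$$b(t):=\rho\sqrt{\sigma_1}-\int_{t_1}^t\big(a+\sigma_1^{-1/2}\big)\,dt,\qquad u:=\tfrac12\big(|F|^2-b^2\big).$$
Since $\int_{t_1}^Ta\,dt=(2+o(1))\sqrt{\beta_0\sigma_1\log\tau_1}$ and $\beta_0<\beta_1$, we have $b(T)/\sqrt{\sigma_1}\to\infty$. Where $u=0$, all eigenvalues of $\nabla^2u=\operatorname{g}+\langle A,F\rangle$ are at least $-ab$. If at most one of them is negative, then $\Delta u\ge-ab$, and
$$u_t=\Delta u-m-b\,b_t\ge b/\sqrt{\sigma_1}-m>0 .$$
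So Lemma \ref{merge} applies. It splits $\{u\le0\}$ into finitely many relatively open and closed pieces, one for each component in the claim. In the ball of radius $b(T)$, each piece is a properly immersed mean curvature flow on $[t_1,T)$.

Apply \eqref{mono} on one piece to the subsolution
$$f=\Big(1-\frac{|F|^2+2m(t-t_1)}{b(T)^2}\Big)_+^3 .$$
By the claim, the Gaussian density of this piece at $(0,T)$ is at most
$$\big(1-2m\sigma_1/b(T)^2\big)^{-3}(1+o(1))=1+o(1).$$
Fix $t_1$ so that this is less than $1+\varepsilon_0$. By Proposition \ref{white}, every piece has bounded curvature near $(0,T)$. This is the desired contradiction. \hfill$\square$

\end{document}
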